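# Sobolev norm explosion in polynomial time for analytic NLS on the circle and the two-torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every analytic gauge-invariant nonlinearity and every $s>1$, we construct solutions of the nonlinear Schrödinger equation on $\mathbb T^2$ whose $H^s$ norm goes from below $\mu$ to above $\mathcal C$ in time at most $(\mathcal C/\mu)^c$. If the nonlinearity is quintic or of higher order, the same holds on the circle.

## 1. The result

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and consider
$$
i\partial_tu=-\Delta u+F'(|u|^2)u,\qquad F(y)=\sum_{n\ge d}f_ny^n,\quad d\ge2,\quad f_d\ne0. \tag{1}
$$
The series has real coefficients and converges near $0$. We seek solutions with $\|u(0)\|_{H^s}\le\mu$ and $\|u(T)\|_{H^s}\ge\mathcal C$, where $s>1$.

### Previous results

* On $\mathbb T^2$, such solutions were found by Colliander, Keel, Staffilani, Takaoka and Tao [1] for the cubic equation, and by Haus and Procesi [2] for the quintic one. Guardia, Haus and Procesi [3] treated all equations (1), with $T\le\exp((\mathcal C/\mu)^c)$.
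* For the cubic equation, Guardia and Kaloshin [4] obtained a time polynomial in the growth factor, without smallness in $H^s$. Their bound for small data is exponential (see the erratum).
* For the defocusing cubic equation on $\mathbb T^2$, Chen [5] recently constructed small data with $\|u(t)\|_{H^s}\to\infty$. For $s>2$ he obtains a solution with $\log\|u(t)\|_{H^s}\asymp(\log t/\log\log t)^{1/2}$. It reaches size $\mathcal C$ in a time superpolynomial in $\mathcal C$.
* On the circle, Grébert and Thomann [6] found energy exchanges for the quintic equation, with a bounded growth factor. Maspero and Murgante [7] obtained large growth for a fractional quasilinear equation. To my knowledge, no such growth from small data was known for (1) on the circle. The introduction of [3] gives evidence against extending its method there.

**Theorem.** *Let $s>1$. There are $c>0$ and $s'>s$, depending only on $F$ and $s$, such that for all $0<\mu\le1$ and $\mathcal C\ge2$, equation (1) has a smooth solution on $[0,T]\times\mathbb T^2$ with*
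$$
\|u(0)\|_{H^{s'}}\le\mu,\qquad \|u(T)\|_{H^s}\ge\mathcal C,\qquad T\le(\mathcal C/\mu)^c .
$$
*If $d\ge3$, the solution is independent of $x_2$, so the statement also holds on $\mathbb T$.*

This improves the main theorem of [3] in three ways.

1. **The time is polynomial**, for every $F$ including the cubic case. This is optimal up to the value of $c$: since $H^s$ is an algebra, going from $\mu\ll1$ to $2\mu$ already takes time at least $C^{-1}\mu^{2-2d}$.
2. **One dimension suffices** for $d\ge3$. Taking functions of $k\cdot x$, with $k$ in the dual lattice, gives the result on every flat torus.
3. The datum is small in a stronger norm than the one that grows.

The datum depends on $\mu$ and $\mathcal C$. No unbounded orbit is claimed.

### Method

As in [1–3], we reduce to a finite resonant set of modes. Energy moves to the root of a tree of six-wave resonances; a binary tree of four-wave resonances plays this role in [5]. Our couplings are much weaker than the nonlinear frequency shifts. We therefore keep their phases locked and drive them slowly, as in autoresonance.

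The drive comes from low-frequency "gears", modelled on the mapping telescope of the doubling map of a circle. The locked state is hyperbolic, and Ważewski's retract argument follows it without exponential losses. For $d=2$, the six-wave coupling comes from a virtual transverse mode, an effect known in confined Bose gases [8].

### Conventions

Let $d'$ be the least $n\ge3$ with $f_n\ne0$, and $d'=\infty$ if there is none. Fix an integer $r\ge300s(d+9)$, with $r\ge d'$ if $d'<\infty$. Constants $C$, and those in $O(\cdot)$ and $\asymp$, depend only on $F$ and $s$.

We fix a large integer $A$, and then take any sufficiently large integer $N$. Put
$$
P=2^N,\quad Q=P^A,\quad D=Q^{\min(1,s-1)/20},\quad B=Q^{10s},\quad G=2^J\in[B^9,2B^9),
$$
$$
\Theta=2(2/3)^{2s}+3^{-2s}<1,\qquad \eta=\Theta^N .
$$
Here $J$ is an integer, and $J\le P$ for large $N$.

We write $X\lesssim Y$ or $X=\tilde O(Y)$ if $|X|\le P^C|Y|$ with $C$ **independent of $A$**. We write $X\approx Y$ if $X\lesssim Y\lesssim X$. Only finitely many such estimates occur, so we can choose $A$ to make every factor $P^C$ less than $D^{1/100}$.

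## 2. A resonant configuration

### 2.1 The gear

A *cycle* of a graph is a real function on its oriented edges that is odd under reversal and has zero divergence. An integer cycle $z$ is a sum of closed walks of total length $|z|_1/2$.

Let $\ell=4^r$. The *gear graph* has a vertex $o$ at level $-1$ and vertices $(j,i)$ at levels $0\le j\le J$, with $i\in\mathbb Z/\ell$. Its edges join

* $o$ to $(0,i)$;
* $(j,i)$ to $(j,i+1)$;
* $(j+1,i)$ to $(j,2i+e)$, for $e\in\{-1,0,1\}$.

The oriented triangles $[o,(0,i),(0,i+1)]$ form the *cone*. For $0\le j<J$, *layer $j$* consists of the triangles
$$
[(j{+}1,i),(j,2i),(j,2i{-}1)],\quad [(j{+}1,i),(j,2i{+}1),(j,2i)],\quad [(j{+}1,i),(j{+}1,i{+}1),(j,2i{+}1)].
$$
We call $\sigma=[o,(0,-1),(0,0)]$ the *spring*. Let $\gamma$ be the positively oriented loop formed by level $J$. Let $\Pi$ be the orthogonal projection onto the span of the triangles other than $\sigma$.

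**Lemma 1.**

(a) *The graph has no other triangles and contains no $K_4$.*

(b) *The triangles other than $\sigma$, together with $\gamma$, are a basis of the cycles. The coordinates of a cycle $z$ are $O(|z|_\infty)$.*

(c) *The $\gamma$-coordinate of $\sigma$ is $1/G$. That of any integer cycle with $|z|_1\le2r$ is $O(1/G)$.*

(d) *The cycle $\zeta=\gamma-\Pi\gamma$ is at least $1/C$ on some oriented edge of $\gamma$.*

*Proof.* (a) A clique lies in two consecutive levels, with at most two vertices in each. Adjacent vertices of one level have exactly one common neighbour in the level below. Both claims follow.

(b) Let $z=\sum x_\tau\tau+t\gamma$ with $x_\sigma=0$. The triangles of the cone, or of one layer, form a cyclic sequence. Consecutive triangles share, with opposite orientations, an edge between two levels, and this edge lies in no other triangle. Thus the coefficients within one sequence differ by at most $3\ell|z|_\infty$. In particular those in the cone are $O(|z|_\infty)$.

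On a positively oriented edge within level $j<J$, the value of $z$ is $x_\tau-x_{\tau'}-x_{\tau''}$. Here $\tau',\tau''$ are in layer $j$, and $\tau$ is in layer $j-1$ (the cone if $j=0$). So the maximum $X_j$ of $|x_\tau|$ on layer $j$ satisfies
$$X_j\le\tfrac12X_{j-1}+C|z|_\infty .$$
This bounds all $x_\tau$, and then $t$, and proves independence. The number of vectors is $\ell+3\ell J$, which is the number of edges minus the number of vertices plus one.

(c) Give the oriented edges $o\to(0,i)$, $(j,i)\to(j,i+1)$ and $(j+1,i)\to(j,2i+e)$ the weights $i\in\{0,\dots,\ell-1\}$, $2^j$ and $e2^j$, respectively. Let $\omega(z)$ be the signed total weight of $z$. Then $\omega(\sigma)=\ell$, $\omega(\gamma)=\ell G$, and $\omega$ vanishes on the other triangles. Hence the $\gamma$-coordinate is $\omega(z)/(\ell G)$.

Consider a closed walk of length at most $r$. If it visits $o$, its weight is $O(1)$. Otherwise let $j$ be its lowest level. On each of its edges, $2^{-j}\omega$ is congruent modulo $\ell$ to the increment of $(j',i)\mapsto2^{j'-j}i$. Its total is therefore a multiple of $\ell$ of size at most $r2^r<\ell$, so it vanishes.

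(d) By (b), $|\zeta|\ge1/C$. Also $|\zeta|^2=\zeta\cdot\gamma=2\sum_{e\in\gamma}\zeta(e)$. ∎

Fix an edge as in (d) and call it the *port*. It lies in exactly one triangle, the *port triangle*.

### 2.2 The set $S$

Take the complete rooted ternary tree of depth $N$. Assign two copies of the gear to each non-leaf node. Let $\mathbb V$ be the space of rational linear forms in indeterminates $\mathbf q,\mathbf z_*,\mathbf z_g,\mathbf y_{g,u}$, where $g$ runs over the gears and $u$ over the vertices of $g$. The set $S\subset\mathbb V$ consists of the following points.

* The *spectator* $*=\mathbf z_*$.
* For each oriented edge $uu'$ of a gear $g$, the point $\mathbf z_g+\mathbf y_{g,u}-\mathbf y_{g,u'}$. We write $\bar c$ for the reverse of an edge $c$.
* The nodes of the tree. The root is $\mathbf q$. If the gears of a node $v$ have ports $c,c'$, then the children of $v$ are
$$\tfrac23(v+c+c')-x,\qquad x\in\{v,c,c'\}.$$

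Nodes, ports and reversed ports are called *light*. We have $|S|\lesssim1$, and all coefficients are bounded and lie in $3^{-N}\mathbb Z$. At each point of $S$, the coefficients of $\mathbf q,\mathbf z_*$ and the $\mathbf z_g$ sum to $1$.

The set $S$ is a union of *blocks*. In order, these are the pair $\{\mathbf q,*\}$; the sets $\{v,c,c'\}\cup\{\text{children of }v\}$, by increasing depth; and the gears. The affine span of each block after the first meets the affine span of the earlier blocks in exactly one point. That point belongs to the new block and to exactly one earlier block.

Each block is affinely isomorphic to $\{e_u-e_{u'}:uu'\text{ an oriented edge}\}$ for a graph without $K_4$: an edge, a triangle, or the gear graph.

For finitely supported measures on $\mathbb V$, write $\lambda\sim\lambda'$ if they give the same integral to every polynomial of degree at most two.

**Lemma 2.**

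(a) *If $\lambda\in\mathbb Z^S$ and $\lambda\sim\delta_{x_1}+\delta_{x_2}$ with $x_1,x_2\in\mathbb V$, then $x_1,x_2\in S$.*

(b) *A vector $\lambda\in\mathbb R^S$ satisfies $\lambda\sim0$ exactly when it is a sum of cycles of the blocks. These components are unique, have $\ell^1$ norm at most $|\lambda|_1$, and are integral if $\lambda$ is.*

*Proof.* In (a), integrating the square of an affine function that vanishes on the support of $\lambda$ shows that $x_1,x_2$ lie in the affine span of that support.

*One block.* Every coordinate takes values in $\{0,\pm1\}$ on the block. So $x_{1u}+x_{2u}$ and $x_{1u}^2+x_{2u}^2$ are integers of equal parity. Then $x_{1u},x_{2u}$ are rational roots of a monic integer polynomial, hence integers.

The coordinates of each $x_i$ sum to zero, and $|x_1|^2+|x_2|^2=4$. Either both $x_i$ have the form $e_u-e_{u'}$, or one is zero and the other has four entries $\pm1$. For distinct non-adjacent $u,u'$ we have
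$$x_{1u}x_{1u'}+x_{2u}x_{2u'}=0.$$
In the first case both products are nonpositive, so both $x_i$ are edges. The second case would give a $K_4$. This proves (a).

For (b), vanishing of the mixed second moments means that $\lambda$ is odd, and vanishing of the first moments then means zero divergence. The remaining moments vanish for odd $\lambda$. Note also that a block has no three collinear points, since its model lies on a sphere.

*Gluing.* Suppose $S_1,S_2$ satisfy (a), neither has three collinear points, and their affine spans meet only in a point of $S_1\cap S_2$. The union then has no three collinear points.

Take the common point as origin, and let $\pi_1,\pi_2$ be the projections in the direct sum of the spans. Since $\pi_j(S_1\cup S_2)=S_j$, pushing $\lambda$ forward gives $\pi_jx_i\in S_j$. The mixed moments give
$$\pi_1x_1\otimes\pi_2x_1+\pi_1x_2\otimes\pi_2x_2=0 .$$
If both terms vanish, then $x_1,x_2\in S_1\cup S_2$. Otherwise $\pi_jx_2=t_j\pi_jx_1\ne0$ with $t_1t_2=-1$. The negative $t_j$ gives three collinear points in $S_j$, a contradiction.

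Finally, if $\lambda\sim0$, then $\lambda=\pi_{1*}\lambda+\pi_{2*}\lambda$, and both terms are $\sim0$. This decomposition is unique, and push-forward does not increase the $\ell^1$ norm. Induction over the blocks completes the proof. ∎

Let $W=\{\lambda\in\mathbb R^S:\lambda\sim0\}$ and $\mathcal L=W\cap\mathbb Z^S$. Their elements vanish at $*$, so we regard them as vectors on $S'=S\setminus\{*\}$.

The *links* are the gear triangles other than springs, together with the *tree links*
$$\tau_v=e_v+e_c+e_{c'}-\sum_{w\text{ child of }v}e_w .$$
Let $W'$ be the span of the links. By Lemmas 1 and 2, each $\lambda\in W$ has a unique expansion
$$
\lambda=\sum_{\tau\text{ link}}n_\tau(\lambda)\,\tau+\frac1G\sum_gn_g(\lambda)\,\gamma_g,\qquad |n_\tau(\lambda)|\le C|\lambda|_1. \tag{2}
$$
The links and springs together also form a basis of $W$.

**Lemma 3.** *Let $\lambda\in\mathcal L$ with $0<|\lambda|_1\le2r$, and let $j=\sum_{v\text{ light}}|\lambda_v|$.*

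(a) *All $n_\tau(\lambda)$ and $n_g(\lambda)$ are $O(1)$.*

(b) *We have $|\lambda|_1\ge6$, with equality only if $\pm\lambda$ is a link or a spring.*

(c) *If $j<6$, then $n_\tau(\lambda)=0$ for every tree link. If $j<2$, then $n_\tau(\lambda)=O(1/G)$ for every port triangle.*

*Proof.* (a) follows from (2) and Lemma 1(c).

(b) A nonzero cycle has at least six points in its support. The blocks are glued along a tree. So if several components are nonzero, two of them each share at most one point with the others, and $|\lambda|_1\ge10$. For a single component, use Lemma 1(a).

(c) Suppose that some tree link occurs. A shallowest such link $\tau_v$ gives $\lambda_v\ne0$. A deepest one gives nonzero values at three children. Each of the two ports $c$ of $v$ satisfies $\lambda_c+\lambda_{\bar c}=n_{\tau_v}\ne0$. Hence $j\ge6$.

If $j<2$, no tree link occurs, so $\lambda_c=-\lambda_{\bar c}=0$ at every port. But $\lambda_c=n_\tau+n_g/G$, where $\tau$ is the port triangle. ∎

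### 2.3 The path of the actions

Define $I^0\in\mathbb R^{S'}$ as follows. The parameter $m\ge D^{10}$ is fixed in Section 4.

* On leaves $I^0=3$, and on the other nodes $I^0=\eta$.
* At a port $c$ of a node $v$ with child $w$, $I^0_c=I^0_{\bar c}=(3I^0_w-I^0_v)/2$.
* On the two edges of each spring that meet $o$, in both orientations, $I^0=m/D$.
* At all remaining points $I^0=m$.

Then $I^0$ is orthogonal to the tree links and even under reversal of gear edges. Hence $I^0\perp W$.

**Lemma 4.** *There is $\xi\perp W'$ with $|\xi|\lesssim1$, $\xi_{\rm root}=1$ and*
$$\xi\equiv\sum_gt_g\gamma_g\pmod{W'},\qquad t_g=O(1),$$
*such that all light entries are at least $\eta$ on the segment from $I^0$ to $I^0+\xi$.*

*Proof.* For a node $v$ of depth $j<N$, put $x_v=2-2^{-j}$. Define
$$\xi=\sum_vx_v\tau_v+\sum_g\big(t_g\zeta_g-x_v\Pi_ge_c\big).$$
In the second sum, $v$ and $c$ are the node and port of $g$.

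On gear $g$ this equals $x_v(e_c-\Pi_ge_c)+t_g\zeta_g$, so $\xi$ is orthogonal to the gear links. At nodes of depth $j<N$ it equals $2^{-j}$, and at leaves it equals $2^{1-N}-2$. By Lemma 1(d) we can choose $t_g=O(1)$ so that $\xi_c=(3\xi_w-\xi_v)/2$, where $w$ is a child of $v$. Then $\xi\perp\tau_v$.

For $j<N-1$ we have $I_c^0=\eta$ and $\xi_c=2^{-j-2}$. For $j=N-1$ we have $I^0_c\ge4$ and $-3\le\xi_c\le0$. In both cases $\xi_{\bar c}=x_v-\xi_c>0$. The lower bound follows. ∎

## 3. Integer frequencies

We use two classical bounds.

* A nondegenerate conic has $O(X^{2/3})$ integer points in a square of side $X\ge1$ (Jarník [9]).
* For nonzero integers $a,b$, the equation $x^2-az^2=b$ has $O_\delta((|ab|X)^\delta)$ integer solutions with $|x|,|z|\le X$, for every $\delta>0$ [10, Lemma 3.5].

**Lemma 5.** *We can give $\mathbf q$ an integer value $q\in[Q,2Q]$, give the other indeterminates integer values $\lesssim1$, and choose a positive integer $L\lesssim1$, with the following properties. Let $k_v\in\mathbb Z$ be the value of $3^Nv$. Then $|k_v|\le L$ on the gears, and for every $\lambda\in\mathbb Z^S$ with $|\lambda|_1\le2r$:*

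(a) *If $\sum\lambda_vk_v^2=0$, then $\lambda\in\mathcal L$. In particular, the $k_v$ are distinct.*

(b) *Suppose that $\sum\lambda_v=2$ and*
$$\sum\lambda_vk_v=w_1+w_2,\qquad \sum\lambda_vk_v^2=w_1^2+w_2^2+L^2(n_1^2+n_2^2-2),$$
*where the $w_i$ are integers and the $n_i$ are positive integers with $|n_1-n_2|\le2r$. Then $n_1=n_2=1$ and $w_1,w_2\in\{k_v:v\in S\}$.*

*Proof.* There are $\lesssim1$ vectors $\lambda$. Regard the $k_v$ as linear forms in $(q,y)$, where $y$ collects the other variables. Since $S$ lies in an affine hyperplane missing $0$, the form $\sum\lambda_vk_v^2$ vanishes identically only for $\lambda\in\mathcal L$.

In (b), put $z=w_1-w_2$ and $e=2(n_1^2+n_2^2-2)\ge0$. Then
$$E_\lambda:=2\sum\lambda_vk_v^2-\Big(\sum\lambda_vk_v\Big)^2=z^2+L^2e. \tag{3}$$
If $e=0$ and $E_\lambda$ is the square of a rational linear form, then $w_1,w_2$ are values of linear forms that solve the two equations identically. Lemma 2(a) then gives the conclusion. It remains to exclude (3) for $e>0$, and for $e=0$ when $E_\lambda$ is not such a square.

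Let $E=at^2+bt+c$ be one of these non-square forms, where $t$ is a variable on which it depends. If $b^2-4ac$ vanishes identically, then $a$ is not a square, and at most one $t$ makes $E$ a square. Otherwise fix the other variables so that $b^2-4ac\ne0$. If all variables have size at most $2X$, Jarník's bound shows that $E$ is a square for at most $P^CX^{2/3}$ values of $t$.

*Choice of $y$.* Take $y$ in a box of side $X=P^{C_1}$. A nonzero polynomial of degree at most two vanishes on a proportion at most $2/X$ of the box. For large $C_1$ we can therefore arrange the following.

* Each nonzero form $\sum\lambda_vk_v^2$ remains nonzero as a polynomial in $q$.
* The discriminant of each $E_\lambda$ with respect to $q$ is nonzero, unless it vanishes identically.
* No non-square $E_\lambda$ that is independent of $q$ takes a square value.

*Choice of $L$ and $q$.* Now $E_\lambda=aq^2+bq+c$ with integers $a,b,c\lesssim1$. Ensuring (a) and the case $e=0$ removes $\lesssim Q^{2/3}$ values of $q$.

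Take $L=P^{C_2}$ larger than every $|c|$, every $|b^2-4ac|$, and every $|k_v|$ on the gears. Consider (3) with $e>0$. The constants $C$ below do not depend on $C_2$.

* If $a=b=0$, there is no solution.
* If $a=0\ne b$, there are at most $P^C\sqrt Q$ choices of $z$ and $P^C\sqrt Q/L$ choices of $(n_1,n_2)$. Each choice determines $q$.
* If $a\ne0$, there are at most $P^CQ/L$ choices of $(n_1,n_2)$. For each of them,
$$(2aq+b)^2-4az^2=b^2-4ac+4aL^2e\ne0 .$$
This has $O_\delta(Q^\delta)$ solutions, hence at most $P$ for large $N$.

In total we remove at most $P^CQ/L$ further values. For large $C_2$, some $q\in[Q,2Q]$ remains. ∎

For a node $v$, let $\pi_v$ be its coefficient of $\mathbf q$. Passing to the three children multiplies it by $-\frac13,\frac23,\frac23$. Thus
$$
k_v=3^N\pi_vq+\tilde O(1)\approx Q,\qquad \sum_{\operatorname{depth}v=j}|\pi_v|^{2s}=\Theta^j. \tag{4}
$$
At the other points of $S$, $k_v\lesssim1$.

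## 4. The reduced Hamiltonian

### 4.1 Normal form

Equation (1) is $i\dot u_k=\partial_{\bar u_k}H$, with $H=H_0+\int F(|u|^2)$, $H_0=\sum|k|^2|u_k|^2$, and normalized measure. Write $\|u\|_1=\sum|u_k|$. For small $\|u\|_1$ the equation is locally well posed in this algebra, with persistence of regularity.

Let $\mathcal P_n$ be the space of polynomials
$$\sum_{k_1+\dots+k_n=l_1+\dots+l_n}c_{k,l}\,u_{k_1}\cdots u_{k_n}\bar u_{l_1}\cdots\bar u_{l_n}$$
with symmetric coefficients, normed by $\sup|c_{k,l}|$. The *divisor* of a monomial is $\sum|k_i|^2-\sum|l_i|^2$. The monomial is *resonant* if its divisor vanishes.

**Lemma 6.** *On a fixed small ball in $\ell^1$ there is a symplectic map $\Gamma$, commuting with translations, reflections and phase rotations, such that*
$$H\circ\Gamma=H_0+Z+\mathcal R,\qquad Z=\sum_{n=d}^rZ_n .$$
*Here $Z_n\in\mathcal P_n$ is resonant and has real coefficients. For $\mathcal Y=\ell^1$ or any Sobolev space of nonnegative order,*
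$$
\|\Gamma^{\pm1}(a)-a\|_{\mathcal Y}\le C_{\mathcal Y}\|a\|_1^2\|a\|_{\mathcal Y},\qquad \|\partial_{\bar a}\mathcal R\|_{\mathcal Y}\le C_{\mathcal Y}\|a\|_1^{2r}\|a\|_{\mathcal Y}. \tag{5}
$$
*Each resonant coefficient of $Z_n$ is $f_n$ plus boundedly many terms*
$$O(1)\,\frac{f_{n_1}\cdots f_{n_j}}{\Omega_1\cdots\Omega_{j-1}},\qquad j\ge2,\quad\sum(n_i-1)=n-1. \tag{6}$$
*The $\Omega_i$ are nonzero integers. They are divisible by $Q^2$ if the frequencies of the monomial lie in $Q\mathbb Z^2$.*

*Proof.* This is the usual Birkhoff construction. The Poisson bracket maps $\mathcal P_n\times\mathcal P_{n'}$ to $\mathcal P_{n+n'-1}$ with norm $O(nn')$, because momentum determines the contracted index.

For $n=d,\dots,r$ in turn, remove the nonresonant part of degree $2n$ by the time-one flow of a generator in $\mathcal P_n$. The generator is obtained by dividing each coefficient by $\pm i$ times its divisor, which is a nonzero integer. The $j$-th term of the Lie series has norm at most $C^{n+j}$ on $\mathcal P_n$. So the homogeneous parts of each transformed nonlinear Hamiltonian have norms at most $C^n$.

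For an element of $\mathcal P_n$ of norm one, Young's inequality bounds the vector field in $\mathcal Y$ by $n^{C_{\mathcal Y}}\|a\|_1^{2n-2}\|a\|_{\mathcal Y}$. This gives (5). Reality, the symmetries and the form (6) are preserved at each step. ∎

### 4.2 Phase space and parameters

We work in the following space $\mathcal X$.

* If $d\ge3$, $\mathcal X$ consists of the functions with spectrum in $Q\mathbb Z\times\{0\}$. Put $\varphi_v=e^{iQk_vx_1}$.
* If $d=2$, $\mathcal X$ consists of the functions even in $x_2$ with spectrum in $Q\mathbb Z\times QL(2\mathbb Z+1)$. Put $\varphi_v=\sqrt2\,e^{iQk_vx_1}\cos(QLx_2)$.

In both cases $\mathcal X$ is the fixed space of a group of symmetries, so it is preserved by (1) and by $\Gamma$. Write
$$a=\Gamma^{-1}(u)=\sum_{v\in S}a_v\varphi_v+w,\qquad w\perp\varphi_v .$$
Call the frequencies of the $\varphi_v$ *inner*, and the other frequencies of $\mathcal X$ *outer*. Lemma 5 has two consequences for the monomials of $Z$ on $\mathcal X$.

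**(R1)** On $w=0$, only monomials $a^\alpha\bar a^\beta$ with $\alpha-\beta\in\mathcal L$ occur.

**(R2)** No monomial has exactly one outer factor. If it has exactly two, then exactly one of them is conjugated.

For (R2), apply Lemma 5(b). When $d\ge3$, take $n_1=n_2=1$. When $d=2$, the outer frequencies are $(Qw_i,\pm QLn_i)$, and conservation of $x_2$-momentum gives $|n_1-n_2|\le2r$. The case of one outer factor reduces to (b) by adding an inner frequency to both sides.

Let $R=3^NqQ$, the $x_1$-frequency of the root, and set
$$\varepsilon^2=\eta^{-1/2}R^{-2s}\approx Q^{-4s}.$$

If $d\ge3$, put $m=D^{10}$, $M=D^{27}$ and $\nu=\nu'=1/M$.

If $d=2$, put
$$M=D^3m,\quad \chi=(\varepsilon^2M)^{d'-3},\quad \nu=\varepsilon^2(Q^{-2}+\chi),\quad \nu'=\varepsilon^2(Q^{-6}+\chi),$$
with $\chi=0$ if $d'=\infty$. Here $m$ is the unique positive solution of $\nu m^3=D^3$.

In both cases,
$$
\nu m^3=D^3,\quad m\ge D^{10},\quad D^3m\le M\le Q^{2s}/D,\quad 2\varepsilon^2M\le Q^{-2},\quad D/B\le\nu'\le\nu. \tag{7}
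$$
This is immediate for $d\ge3$. For $d=2$, the bound $\nu\ge\varepsilon^2Q^{-2}$ gives $M\lesssim D^4Q^{(2+4s)/3}\le D^{-9}Q^{2s}$. Hence $2\varepsilon^2M\le Q^{-2}$ and $\chi\le1$, which in turn gives $m\ge Q$. Finally $\nu'\ge Q^{-4}\nu\ge D^3Q^{-4-6s}$.

**Lemma 7.** *There are $m_*\in[\varepsilon^2M,2\varepsilon^2M]$ and a real $\kappa$ with $|\kappa|\asymp m_*^{d-2}$ such that the following holds. Set*
$$w=0,\qquad |a_*|^2=m_*,\qquad a_v=\varepsilon\sqrt{I_v}\,e^{i(\operatorname{sign}\kappa)\theta_v}\quad(v\in S').$$
*Then $Z$ equals $-2\kappa\varepsilon^4\mathcal H$ plus a function of $\sum I_v$, where $\mathcal H=\frac12|I|^2+U$ and*
$$
U=U_0(I)+\sum_{p=3}^r\ \sum_{\substack{|\alpha|=|\beta|=p\\ \alpha-\beta\in\mathcal L}}c_{\alpha\beta}\,I^{(\alpha+\beta)/2}\cos\big((\alpha-\beta)\cdot\theta\big),\qquad c_{\alpha\beta}=c_{\beta\alpha}. \tag{8}
$$
*Moreover:*

(i) *The first and second derivatives of $U_0$ are $\lesssim D^{-1}$ for $|I|_\infty\le M$.*

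(ii) *We have $c_{\alpha\beta}\lesssim\nu$ for $p=3$, and $c_{\alpha\beta}\lesssim\nu'M^{3-p}$ for $p\ge4$.*

(iii) *For $p=3$, we have $|c_{\alpha\beta}|\gtrsim\nu$ if $\alpha-\beta$ is a gear triangle, and $|c_{\alpha\beta}|\gtrsim\nu'$ if it is a tree link.*

*Proof.* By (R1), the restriction of $Z$ depends on $a_*$ only through $m_*$. Let $b_n=\int|\varphi_v|^{2n}$, a positive constant independent of $v$. A monomial on $S'$ with $|\alpha|=|\beta|=p$ and $\alpha-\beta\in\mathcal L$ has coefficient
$$
C_{\alpha\beta}(m_*)=\sum_{n=\max(d,p)}^r\left[f_nb_n\binom np^2\binom p\alpha\binom p\beta+e_{n\alpha\beta}\right]m_*^{n-p}.
$$
By (6), $e_{d\alpha\beta}=0$ and $e_{n\alpha\beta}=O(Q^{-2})$. For $d=2$ and $4\le n<d'$, only $f_2$ occurs in (6), so $e_{n\alpha\beta}=O(Q^{-4})$.

For $p\le2$, Lemma 3(b) forces $\alpha=\beta$. Apart from the $e$-terms, these monomials sum to a function of $\sum|a_v|^2$ minus $\kappa\sum|a_v|^4$, where
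$$\kappa=\sum_nf_nb_n\binom n2^2m_*^{n-2}.$$
The $e$-terms with $p=1,2$ form $U_0$. After normalization their coefficients are $O(Q^{-2}\varepsilon^2M^{3-p})$. Since $\varepsilon^2M^2\lesssim1$, this proves (i).

For $p\ge3$,
$$|c_{\alpha\beta}|M^{p-3}\asymp\varepsilon^2m_*^{2-d}\,|C_{\alpha\beta}|\,m_*^{p-3}.$$
If $d\ge3$, then $|C_{\alpha\beta}|m_*^{p-3}=O(m_*^{d-3})$, and for $p=3$ the term $n=d$ dominates. This proves (ii) and (iii) for any admissible $m_*$.

Now let $d=2$. Then $|C_{\alpha\beta}|m_*^{p-3}$ is $O(Q^{-2}+\chi)$ for $p=3$ and $O(Q^{-4}m_*+\chi)$ for $p\ge4$. As $m_*\le Q^{-2}$, this proves (ii).

For (iii) we compute $e_{3\alpha\beta}$. The two sides of a gear triangle or tree link have the form $k_i=z+p_i$ and $k_i'=z-p_i$, with $p_1+p_2+p_3=0$ and $p_i\ne0$. The coefficient comes from half the bracket of the nonresonant quartic Hamiltonian with its generator.

A contraction is specified by $i<j$, an index $l$, and an intermediate mode
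$$\sqrt2\,e^{iQ(k_i+k_j-k_l')x_1}\cos(nQLx_2),\qquad n\in\{1,3\}.$$
Both quartic vertices have weight $4f_2h_n$, where $h_1=\frac32$ and $h_3=\frac12$. The divisor is
$$-2Q^2\big[(p_i+p_l)(p_j+p_l)+Y_n\big],\qquad Y_1=0,\quad Y_3=4L^2 .$$
The nine products $(p_i+p_l)(p_j+p_l)$ consist of each $p_ip_j$ once and each $-2p_ip_j$ twice. So for $n=1$ the reciprocals of the divisors cancel. What remains is a fixed nonzero multiple of
$$
\frac{f_2^2}{Q^2}\sum_{i<j}\frac{3Y_3}{(Y_3+p_ip_j)(Y_3-2p_ip_j)} .
$$
For a gear triangle, $|p_i|\le L$. All three terms are positive, and $e_{3\alpha\beta}\approx Q^{-2}$. For a tree link, $p_i\approx Q$ by (4). All three terms are negative, and $e_{3\alpha\beta}\approx Q^{-6}$.

If $d'>3$, this is the constant term of the polynomial $C_{\alpha\beta}$. If $d'<\infty$, the coefficient of $m_*^{d'-3}$ has modulus $\asymp1$.

These polynomials have $\lesssim1$ complex roots in total. Choose $m_*\in[\varepsilon^2M,2\varepsilon^2M]$ at distance $\gtrsim\varepsilon^2M$ from all of them. Then $|m_*-t|\gtrsim m_*+|t|$ for every root $t$. By factorization, each $|C_{\alpha\beta}(m_*)|$ is $\gtrsim$ the sum of the moduli of its terms. This proves (iii). ∎

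## 5. The outer modes stay small

Remove the linear phase from each $a_v$. This leaves $Z$ unchanged, because $Z$ is resonant. Introduce the slow time $t'=2|\kappa|\varepsilon^2t$, and set
$$
T_0=GD^{-3/4},\qquad T=\frac{T_0}{2|\kappa|\varepsilon^2}\le B_1:=B^{d+9}. \tag{9}
$$
Our choice of $r$ gives $Q^{-r}\le B_1^{-30}$.

**Lemma 8.** *Suppose $w(0)=0$ and $|a_*(0)|^2=m_*$. As long as $t\le T$ and $\eta/2\le I_v\le M$ for all $v\in S'$, the solution continues smoothly, satisfies $\|a\|_1\le Q^{-1/2}$, and obeys*
$$
\frac{dI}{dt'}=-\partial_\theta\mathcal H+\mathrm{err},\qquad \frac{d\theta}{dt'}=\partial_I\mathcal H+\omega(t')\mathbf 1+\mathrm{err}. \tag{10}
$$
*Here $\omega$ is a scalar, and the errors have norm at most $G^{-2}$.*

*Proof.* Assume, for a continuity argument, that $\|w\|_1\le B_1^{-10}$ and $|a_*|^2\le2m_*$. Then (7) gives $\|a\|_1\le Q^{-1/2}$.

By (R2), only monomials of $Z$ with at least three outer factors change $\|w\|_{L^2}$. Hence
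$$\frac d{dt}\|w\|_{L^2}^2\le C\|w\|_1\|w\|_{L^2}^2+CQ^{-r}\|w\|_{L^2},$$
and so $\|w\|_{L^2}\le CB_1^{-29}$.

Next let $K_1\ge K_2\ge K_3$ be the three largest values of $\langle k\rangle$ in a resonant monomial. From $\sum\pm\langle k\rangle^2=0$ we get $K_1\le CK_2$. Moreover, either $K_1\le CK_3$, or the two largest have opposite signs and $K_1^2-K_2^2\le CK_3^2$. In both cases
$$\Big|\sum\pm\langle k\rangle^4\Big|\le CK_1K_2K_3^2 .$$
The terms with $K_3\le B$ contribute at most $CB^2\|a\|_{H^1}^2\le CB^2\|a\|_{H^2}$ to $\frac d{dt}\|a\|_{H^2}^2$. If $K_3>B$, the third factor is outer, and the contribution is at most $C\|w\|_1\|a\|_{H^2}^2$. Therefore
$$\frac d{dt}\|a\|_{H^2}\le CB^2+C\big(\|w\|_1+Q^{-r}\big)\|a\|_{H^2}.$$
Since $\|a(0)\|_{H^2}\le B^2$, we get $\|a\|_{H^2}\le B_1^2$. Interpolation gives
$$\|w\|_1\le C\|w\|_{L^2}^{1/2}\|w\|_{H^2}^{1/2}\le B_1^{-13}.$$

The equations for the $a_v$ differ from those of $Z|_{w=0}$ by $O(B_1^{-10})$. The latter conserve $|a_*|^2$, so $|a_*|^2=m_*+O(B_1^{-9})$. This closes the continuity argument.

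Replacing $|a_*|^2$ by $m_*$ in the other equations costs $O(B_1^{-9})$. Passing to $(I,\theta,t')$ multiplies the errors by a factor $\lesssim B^d$. This gives (10). ∎

## 6. Following the locked state

In this section, dots denote derivatives in $t'$.

### 6.1 Coordinates

For a link or spring $\lambda$, the two terms of (8) with $p=3$ and $\alpha-\beta=\pm\lambda$ sum to $V_\lambda(I)\cos(\lambda\cdot\theta)$.

Suppose that $I=I^0+\tilde O(1)$ and that all light actions are at least $\eta/2$. Lemma 7 and (7) give the following sizes.

| $\lambda$ | modulus of $V_\lambda$ |
|---|---|
| tree link | $\gtrsim\nu'$ |
| port triangle | $\approx D^3/m$ |
| any other link | $\gtrsim D^2$ |
| spring | $\approx D$ |

A term with $p\ge4$ and $j$ light factors has amplitude
$$|c_{\alpha\beta}|I^{(\alpha+\beta)/2}\lesssim\nu'D^{-3}m^{3-j/2}\le m^{-j/2}. \tag{11}$$
The number of terms in (8) is $\lesssim1$.

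Links and springs are linearly independent. We can therefore choose $\theta^0$ such that, for every link $\tau$ and gear $g$,
$$\cos(\tau\cdot\theta^0)=\operatorname{sign}V_\tau,\qquad V_{\sigma_g}(I^0)\sin(\sigma_g\cdot\theta^0)=t_gD^{3/4}.$$
Lift the angles to $\mathbb R$, and define $x,h,\phi,\psi$ by
$$
I=I^0+h+\sum_{\tau\text{ link}} x_\tau\tau,\quad h\perp W',\qquad \phi_\tau=\tau\cdot(\theta-\theta^0),\qquad \psi_g=\frac{\gamma_g\cdot(\theta-\theta^0)}G .
$$
By (2),
$$\lambda\cdot\theta=\lambda\cdot\theta^0+\sum n_\tau(\lambda)\phi_\tau+\sum n_g(\lambda)\psi_g\qquad(\lambda\in\mathcal L).$$
So $\mathcal H$ is a function of $(x,\phi,h,\psi)$. We work in the region
$$
\mathcal D:\qquad |x|\le D^{-1/2},\quad |\phi|_\infty\le D^{-1/2},\quad|\psi|_\infty\le D^{-1/2},\quad \operatorname{dist}(h,[0,1]\xi)\le D^{-1/8}.
$$
By Lemma 4, the estimates above and the action bounds of Lemma 8 hold in $\mathcal D$.

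### 6.2 Estimates in $\mathcal D$

**Derivatives in the actions.** We claim that
$$\partial_IU,\ \partial_I^2U\lesssim D^{-1}. \tag{12}$$
A term with $p=3$ is a product of three actions, a tree link, or a gear triangle. In a gear triangle, opposite orientations have actions comparable in the sense of $\approx$. So in all three cases the derivatives are $\lesssim\nu m^2=D^3/m$. For $p\ge4$, (11) gives $\tilde O(m^{-1/2})$ for a derivative in a light action, and $\tilde O(D/m)$ for any other. A second derivative costs $\tilde O(1)$. With Lemma 7(i), this proves (12).

**Dominance of each link.** For every link $\tau$,
$$
\sum_{\text{other terms}}|c_{\alpha\beta}|I^{(\alpha+\beta)/2}\,|n_\tau(\alpha-\beta)|\lesssim|V_\tau|/D. \tag{13}
$$
The sum omits the two terms defining $V_\tau$. Only springs and terms with $p\ge4$ contribute to it. There are three cases.

* For a tree link, Lemma 3(c) requires at least six light factors. By (11) the sum is $\lesssim\nu'D^{-3}$.
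* For a port triangle, terms with at least two light factors contribute $\lesssim1/m$. By Lemma 3(c), the others contribute $\lesssim D/G$.
* For any other link, the sum is $\lesssim D$.

Comparison with the table proves (13).

**The slow variables.** Only $\sigma_g$ and terms with $p\ge4$ depend on $\psi_g$. In $\mathcal D$, the phase of $\sigma_g$ differs from $\sigma_g\cdot\theta^0$ by $\tilde O(D^{-1/2})$, and $V_{\sigma_g}(I)-V_{\sigma_g}(I^0)\lesssim D^2/m$. Hence
$$-\partial_{\psi_g}\mathcal H=t_gD^{3/4}+\tilde O(D^{1/2}).$$
By the chain rule,
$$\partial_\theta\mathcal H=\sum_\tau\tau\,\partial_{\phi_\tau}\mathcal H+G^{-1}\sum_g\gamma_g\,\partial_{\psi_g}\mathcal H .$$
The projection of $\sum t_g\gamma_g$ onto $(W')^\perp$ is $\xi$, and both $I^0$ and $\mathbf 1$ are orthogonal to $W$. So (10) gives
$$
\dot h=\frac{\xi+\tilde O(D^{-1/4})}{T_0},\qquad \dot\psi=\tilde O(1/G), \tag{14}
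$$
$$
\dot x=-\partial_\phi\mathcal H+\tilde O(D/G),\qquad \dot\phi=\partial_x\mathcal H+\tilde O(G^{-2}). \tag{15}
$$
If $h(0)=\psi(0)=0$, then for $t'\le T_0$, as long as the orbit stays in $\mathcal D$,
$$
h=(t'/T_0)\,\xi+\tilde O(D^{-1/4}),\qquad \psi=\tilde O(D^{-3/4}). \tag{16}
$$
Thus the constraints on $h$ and $\psi$ hold strictly.

### 6.3 The moving saddle

Let $\mathsf A=(\tau\cdot\tau')$ be the Gram matrix of the links. By (2), its least eigenvalue is $\gtrsim1$. Since $I^0+h\perp W'$, estimate (12) gives
$$\partial_x\mathcal H=\mathsf Ax+\tilde O(D^{-1}),\qquad \partial_x^2\mathcal H\ge B^{-1}\mathrm{Id}.$$
By (13) and Lemma 3(a),
$$-\partial_{\phi_\tau}\mathcal H=|V_\tau|\big(\sin\phi_\tau+\tilde O(D^{-1})\big),\qquad -\partial_\phi^2\mathcal H\ge B^{-1}\mathrm{Id}.$$
The last inequality follows from diagonal dominance and $|V_\tau|\gtrsim\nu'\ge D/B$. The full Hessian of $\mathcal H$ in $(x,\phi,h,\psi)$ has norm $\lesssim D^3$, hence at most $B$.

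Fix $(h,\psi)$ and consider the field $\mathsf F=(\partial_x\mathcal H,-\partial_\phi\mathcal H)$ in the variables $(x,\phi)$. It points strictly outward on the boundary of
$$\{|x|\le\tfrac12D^{-1/2}\}\times\{|\phi|_\infty\le\tfrac12D^{-1/2}\},$$
so it has a zero $z_0(h,\psi)$ in this set. The symmetric part of its Jacobian is at least $B^{-1}\mathrm{Id}$. The zero is therefore unique and smooth in $(h,\psi)$, with derivative of norm at most $B^2$.

Put $(X,Y)=(x,\phi)-z_0(h,\psi)$ and $\rho=|(X,Y)|$. Then $\mathsf F\cdot(X,Y)\ge B^{-1}\rho^2$ and $|\mathsf F|\le B\rho$. By (14) and (15), $(\dot X,\dot Y)$ differs from $(-\partial_\phi\mathcal H,\partial_x\mathcal H)$ by at most $B^4/G\le B^{-5}$. Consequently
$$
\frac{d}{dt'}(X\cdot Y)\ge B^{-1}\rho^2-B^{-5}\rho,\qquad \Big|\frac d{dt'}\rho^2\Big|\le2B\rho^2+2B^{-5}\rho .
$$
Define $\Lambda_\pm=\pm X\cdot Y+B^{-3}\rho^2$ and $b=B^{-6}$. Since $\Lambda_\pm\le\rho^2$, the equality $\Lambda_\pm=b$ forces $\rho\ge B^{-3}$. Hence
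$$
\dot\Lambda_+>0\ \text{ when }\Lambda_+=b,\qquad \dot\Lambda_-<0\ \text{ when }\Lambda_-=b. \tag{17}
$$
If both $\Lambda_\pm\le b$, then $\rho\le B^{-3/2}$, so the constraints on $x$ and $\phi$ in $\mathcal D$ hold strictly.

### 6.4 Shooting

For $y$ in the closed ball $(1+2B^{-3})|y|^2\le b$, take the solution of (1) with initial data
$$w=0,\qquad a_*=\sqrt{m_*},\qquad h=0,\qquad\psi=0,\qquad X=Y=y.$$
We fix the angles by requiring $\theta(0)-\theta^0\in W$. The datum $u(0)=\Gamma(a(0))$ is smooth and depends continuously on $y$.

Initially $\Lambda_-\le0$ and $\Lambda_+\le b$, with $\Lambda_+=b$ exactly on the boundary sphere. By Lemma 8, (16) and (17), the solution continues in the interior of $\mathcal D$, with $\Lambda_-<b$, as long as $t'\le T_0$ and $\Lambda_+\le b$.

Suppose that every one of these solutions reaches $\Lambda_+=b$ before time $T_0$. The crossing is transversal by (17). So the first hitting time is continuous in $y$, and it is zero on the boundary sphere. At that time
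$$2X\cdot Y=\Lambda_+-\Lambda_->0,$$
so $X\ne0$. Then $y\mapsto X/|X|$ is a continuous map from the ball to the unit sphere that equals $y/|y|$ on the boundary. This contradicts the no-retraction theorem.

Hence one of these solutions stays in $\mathcal D$ up to $t'=T_0$. By (16) and $\xi_{\rm root}=1$, it satisfies
$$I_{\rm root}\ge\tfrac12\qquad\text{at }t=T. \tag{18}$$

## 7. Proof of the theorem

Take the solution just constructed. By (5), the $H^s$ norms of $u$ and $a$ are comparable. By (18),
$$\|u(T)\|_{H^s}^2\ge C^{-1}\varepsilon^2R^{2s}=C^{-1}\eta^{-1/2}.$$

At time zero, $I_v\le2I^0_v$. By (4), the nodes contribute to $\|a(0)\|_{H^s}^2$ at most
$$C\varepsilon^2R^{2s}\Big(\Theta^N+\eta\sum_{j<N}\Theta^j\Big)\le C\eta^{1/2}.$$
The other points of $S$ have frequencies $\lesssim Q$. By (7) and $R\ge Q^2$, they contribute
$$\lesssim\varepsilon^2MQ^{2s}\le\varepsilon^2R^{2s}/D,$$
which is less than $\eta^{1/2}$ for large $A$. Thus $\|a(0)\|_{H^s}\le C\eta^{1/4}$.

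All frequencies of $a(0)$ satisfy $\langle k\rangle\le B=2^{10sAN}$. Choose $s'>s$, independently of $N$, so that $B^{s'-s}=\eta^{-1/8}$. Using (5) and (9), we have for all large $N$
$$
\|u(0)\|_{H^{s'}}\le C\,\Theta^{N/8},\qquad \|u(T)\|_{H^s}\ge C^{-1}\Theta^{-N/4},\qquad T\le2^{10s(d+9)AN}.
$$
The integer $A$ and the threshold for $N$ depend only on $F$ and $s$. Since $\mathcal C/\mu\ge2$, we may take $N$ to be the integer part of a sufficiently large fixed multiple of $\log(\mathcal C/\mu)$. This gives the three inequalities of the theorem.

For $d\ge3$, the solution lies in $\mathcal X$ and is therefore independent of $x_2$. ∎
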